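\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\db}{\bar\partial}
\newcommand{\bp}{\begin{pmatrix}}
\newcommand{\ep}{\end{pmatrix}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hg}{Hg}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
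\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Linear Lagrangians and the Hodge conjecture]
{Linear Lagrangians in a torus and the Hodge conjecture for Kuga--Satake varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve explicitly a Maurer--Cartan equation for $48$ linear Lagrangians in an abelian eightfold, using their \emph{non-transversal} products. A Fourier--Mukai transform and homological perturbation theory turn the solution into vector bundles on Kuga--Satake varieties. As a consequence, the Hodge conjecture holds for all powers of the Kuga--Satake variety of any Hodge structure of K3 type with form $U^2\oplus\langle-1,-1,-1,-d\rangle$, $d>0$. For each real quadratic field, this covers a six-dimensional family of abelian $16$-folds whose very general member is simple and has Hodge classes not generated by divisor classes and Weil classes.
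\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Lagrangian submanifold defines an object of a Fukaya category only after one solves a Maurer--Cartan equation in its $A_\infty$-algebra. By homological mirror symmetry, a solution should give a complex of coherent sheaves on the mirror, and hence algebraic cycles. It has long been hoped that this produces cycles for the Hodge conjecture. The difficulty is to find solutions; see Lekili--Sheridan \cite{LS}. Linear Lagrangians in tori are the case where one can compute. For lines in a plane, Kajiura \cite{Ka} derived all the $A_\infty$-products, including the non-transversal ones, by applying homological perturbation theory (HPT) to a DG category, following Kontsevich--Soibelman \cite{KoSo}. He proposed to pass to higher dimensions and to noncommutative deformations. In this paper we use non-transversal products and such deformations, for \emph{complex} linear Lagrangians, to prove new cases of the Hodge conjecture.

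The varieties in question are the Kuga--Satake varieties $\KS(T)$ of polarized Hodge structures $T$ of K3 type. The main theorem (Theorem \ref{thm:main}) gives the Hodge conjecture for all powers of $\KS(T)$ when the quadratic form of $T$ is similar to
\[
 T_d=U^2\oplus\langle-1,-1,-1,-d\rangle,\qquad d\in\Q_{>0},
\]
where $U$ is the hyperbolic plane. No genericity is assumed, and all $T$ of dimension at most seven follow by specialization. If $d$ is not a square and $T$ is very general, the simple factor of $\KS(T)$ has dimension $16$. Its endomorphism algebra is a quaternion algebra over $\Q(\sqrt d)$, and its Hodge group is a form of $\Spin(8)$.

Let us recall earlier work. For the forms $U^2\oplus\langle-a,-b\rangle$, the variety $\KS(T)$ is isogenous to a power of a Weil fourfold of discriminant one. The Weil classes are algebraic by Markman \cite{Ma1}, and all powers were treated by Floccari \cite{Fl}; see also \cite{FF}. Markman then treated all Weil fourfolds and the split Weil sixfolds \cite{Ma2}. For $\dim T=7$, the exceptional classes of codimension two were studied by van Geemen--Verra \cite{vGV}, who left their algebraicity open. The preprint \cite{O1} constructs the Kuga--Satake correspondence, and proves the Hodge conjecture for all powers, for K3 surfaces whose transcendental form embeds in $T_1$. Together with \cite[Theorem 3.5]{Fl}, this gives the case $d=1$ of our theorem, and it is the closest earlier result. An announced proof for all K3 surfaces \cite{O2} would have given every $d$. To our knowledge it is one of the three withdrawn preprints whose common error, in the construction of unobstructed Lagrangians, is explained in \cite{LS}. We use none of these results.

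Our construction has three steps. First, we attach to the root lattice $D_4$ a direct sum $\cM$ of structure sheaves of Lagrangian subtori of an abelian eightfold $X$. The summands are obstructed under certain deformations of $X$. However, many pairs of them meet along divisors, and the resulting products allow us to write the obstruction class of $\cM$ as the square of an explicit element of $\Ext^1(\cM,\cM)$. This works for a seven-dimensional space of deformations, which includes a noncommutative one and a gerby one. The off-diagonal part of the equation consists of the quiver relations of Khoroshkin--Schechtman \cite{KhS}. The configuration was suggested by Schoen's surfaces \cite{Sch}.

Second, we pass to $X\times X$ and apply a partial Fourier--Mukai transform. This gives a sum $\cF$ of projectively flat bundles on an abelian $16$-fold, on which all seven directions become deformations of the complex structure. This doubling device is taken from Markman \cite{Ma2}.

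Third, we show that no higher obstruction appears. We do not use semiregularity. Instead, the Dolbeault algebra of $\cF$ has a second differential, as in Verbitsky's theory of hyperholomorphic bundles \cite{Ve} (see also \cite{MO}), and it kills the higher terms of the perturbation series in the manner of Tian and Todorov. Thus $\mathrm{ch}_2(\cF)$ remains algebraic, and this one class suffices.

The plan is the following. Section \ref{sec:HPT} contains the perturbation theory. In section \ref{sec:main} we state the main theorem and present the Maurer--Cartan element explicitly. Section \ref{sec:ex} explains it through smaller examples. The proof occupies section \ref{sec:proof}, and section \ref{sec:end} describes its limits.

Throughout, Hodge structures and cycle classes have rational coefficients, and $E:=\C/\Z[\ii]$. We write $\kappa\,dz\wedge d\bar z$ for the invariant curvature form of the line bundle $\cO_E(0)$, so $\kappa$ is a nonzero real number.

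\section{Dolbeault DG algebras and their perturbation theory}\label{sec:HPT}

\subsection{Sums of projectively flat bundles}

Let $Y$ be a complex torus with linear coordinates $z_1,\dots,z_n$ and the standard flat metric.

\begin{defn}
A Hermitian holomorphic bundle $\cF=\bigoplus_i\cF_i$ on $Y$ is \emph{admissible} if $\cF_i$ has curvature $\kappa\sum(H_i)_{jk}\,dz_j\wedge d\bar z_k\cdot\Id$ for constant real symmetric matrices $H_i$, and if there is a real matrix $J$ with
\[
 J^T=-J,\qquad J^2=-1,\qquad JH_i=-H_iJ\quad\text{for all }i .
\]
\end{defn}

Let $\cF$ be admissible, and let $A=A^{0,*}(Y,\End\cF)$ be its Dolbeault DG algebra. Write $\nabla_j,\nabla_{\bar j}$ for the covariant derivatives, $e_j$ for $d\bar z_j\wedge$, and $\iota_j$ for the adjoint contraction. Then $\db=\sum e_j\nabla_{\bar j}$ and $\db^*=-\sum\iota_j\nabla_j$. Let $\Delta$ be the $\db$-Laplacian, $P$ the harmonic projection and $G$ the Green operator. The contracting homotopy $h=\db^*G$ satisfies
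\[
 \db h+h\db=\Id-P .
\]

For a constant complex matrix $\mu$, put
\[
 D_\mu=\sum\mu_{jk}e_j\nabla_k,\qquad
 F_\mu=\kappa\bigoplus_i\sum(\mu H_i)_{jk}\,d\bar z_j\wedge d\bar z_k\in A^2 .
\]
The operator $D_\mu$ is a derivation of $A$, and $(\db+D_\mu)^2=F_\mu$ on $A^{0,*}(Y,\cF)$. For small $\mu$, let $Y_\mu$ be the real torus $Y$ with the complex structure whose $(0,1)$-vectors are $\partial_{\bar z_j}+\sum_k\mu_{jk}\partial_{z_k}$.

\begin{lem}\label{lem:D}
Put $D:=D_J$.
\begin{itemize}
\item[(i)] $D$ anticommutes with $\db$, $h$ and every $D_\mu$. Moreover $DP=PD=0$, and a $D$-closed element killed by $P$ is $D$-exact.
\item[(ii)] $PD_\mu P=0$ for every $\mu$.
\end{itemize}
\end{lem}

\begin{proof}
We work on one summand $\Hom(\cF_i,\cF_{i'})$. There $[\nabla_j,\nabla_k]=0$ and $[\nabla_j,\nabla_{\bar k}]=K_{jk}$, where $K=\kappa(H_{i'}-H_i)$. We have $JKJ^T=-K$, and so $\operatorname{tr}K=0$.

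(i) The operator $D$ anticommutes with $D_\mu$ because the $\nabla_j$ commute, with $\db$ because $JK$ is symmetric, and with $\db^*$ because $\sum J_{jk}\nabla_j\nabla_k=0$. Expanding the anticommutators gives
\begin{align*}
 \Delta&=-\sum\nabla_j\nabla_{\bar j}+\sum K_{jk}e_j\iota_k,\\
 DD^*+D^*D&=-\sum\nabla_{\bar j}\nabla_j-\sum(JKJ^T)_{jk}e_j\iota_k .
\end{align*}
These two operators are equal. Hence $D$ commutes with $G$, and the remaining assertions follow from the Hodge decomposition for $D$.

(ii) The two terms of $\Delta$ act on different factors of (sections)$\,\otimes\,$(constant forms). Each is self-adjoint, with discrete spectrum bounded below. Since $\Delta\ge0$, its kernel is either zero or the tensor product of the two lowest eigenspaces. In the latter case write $P=P_0\otimes P_1$. The identity $\nabla_k=-(\db^*e_k+e_k\db^*)$ gives $P\nabla_kP=0$, and so $P_0\nabla_kP_0=0$. Therefore $Pe_j\nabla_kP=P_0\nabla_kP_0\otimes P_1e_jP_1=0$.
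\end{proof}

\subsection{Homological perturbation theory for the Maurer--Cartan equation}

\begin{thm}\label{thm:HPT}
Let $\cF$ be admissible, and suppose that $[F_\mu]\in H^2(A)$ is the square of a class in $H^1(A)$. Then, for all sufficiently small $\tau\in\C$, the smooth bundle underlying $\cF$ has a holomorphic structure on $Y_{\tau\mu}$.
\end{thm}

\begin{proof}
Choose a harmonic $\alpha_1\in A^1$ with $P(F_\mu+\alpha_1^2)=0$, and consider the equation
\begin{equation}\label{eq:fix}
 \alpha=t\alpha_1-h\,(t^2F_\mu+t^2D_\mu\alpha+\alpha^2).
\end{equation}
A Sobolev completion of $A$ of high order is a Banach algebra on which $h$ and $hD_\mu$ are bounded. By the implicit function theorem, \eqref{eq:fix} has a solution $\alpha=\sum_{k\ge1}t^k\alpha_k$, holomorphic for small $t$. For $k\ge2$ we have $\alpha_k=-hR_k$, where
\[
 R_2=F_\mu+\alpha_1^2,\qquad
 R_k=D_\mu\alpha_{k-2}+\sum_{j=1}^{k-1}\alpha_j\alpha_{k-j}\quad(k\ge3).
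\]

We claim that $R_k$ and $\alpha_k$ are $D$-exact for all $k\ge2$. The assertion for $\alpha_k$ follows from that for $R_k$, since $h$ anticommutes with $D$. We have $D\alpha_1=0$, and $DF_\mu=0$ because $F_\mu$ is parallel. Thus $R_2$ is $D$-closed and killed by $P$, so it is $D$-exact. The same holds for $D_\mu\alpha_1$ by Lemma \ref{lem:D} (ii). By induction, every other term of $R_k$ is either $D_\mu$ of a $D$-exact element or a product of a $D$-exact and a $D$-closed element. This proves the claim. In particular $PR_k=0$.

The operator $\delta=\db+t^2D_\mu+\alpha$ on $A^{0,*}(Y,\cF)$ has square
\[
 \delta^2=t^2F_\mu+(\db+t^2D_\mu)\alpha+\alpha^2=\sum_{k\ge2}t^k(\db\alpha_k+R_k).
\]
If the coefficients of order less than $k$ vanish, then $[\delta,\delta^2]=0$ gives $\db R_k=0$. Hence $\db\alpha_k=-\db hR_k=-R_k$. By induction $\delta^2=0$. Together with $\db^*\alpha=0$, this is an elliptic system for small $t$, so $\alpha$ is smooth. The equation $\delta^2=0$ says that the components of $\delta$ define an integrable $(0,1)$-connection on $Y_{t^2\mu}$. The Koszul--Malgrange theorem finishes the proof.
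\end{proof}

\subsection{The obstruction class for sheaves}\label{ssec:chi}

Let $\cE$ be a coherent sheaf on an abelian variety $Z$. For $\omega\in H^1(\cO_Z)$ put $\chi_\cE(\omega)=\omega\cdot\Id$. For $v\in H^0(T_Z)$, let $\chi_\cE(v)$ be $\kappa^{-1}$ times the contraction of $v$ with the Atiyah class, normalized to be the curvature class when $\cE$ is a bundle. Up to universal constants, these are the Kodaira--Spencer classes of twisting $\cE$ by flat line bundles and of translating $\cE$. They come from natural transformations $\Id\to[1]$. Hence they anticommute and define an algebra homomorphism
\[
 \chi_\cE:\ {\textstyle\bigwedge^*}\big(H^1(\cO_Z)\oplus H^0(T_Z)\big)\to\Ext^*(\cE,\cE).
\]
The map $\chi$ is compatible with direct sums, external tensor products and direct images under isogenies. For an abelian subvariety $L$, the map $\chi_{\cO_L}$ kills the vectors tangent to $L$ and the forms vanishing on $L$. It identifies $\Ext^*(\cO_L,\cO_L)$ with the exterior algebra of the quotient. For an admissible bundle, the definitions give
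\begin{equation}\label{eq:chiF}
 \chi_\cF\Big(\sum\mu_{jk}\,d\bar z_j\wedge\partial_{z_k}\Big)=\kappa^{-1}[F_\mu].
\end{equation}

Let $\cP$ be the Poincar\'e bundle on $E^n\times E^n$, with coordinates $(w,y)$ and curvature $\kappa\sum(dw_j\wedge d\bar y_j+dy_j\wedge d\bar w_j)$. Let $\Phi$ be the Fourier--Mukai transform with kernel $\cP$ in the second factor. It takes complexes on $E^n\times E^n$ with coordinates $(u,w)$ to complexes on $E^n\times E^n$ with coordinates $(u,y)$.

\begin{lem}\label{lem:FM}
The functor $\Phi$ intertwines the maps $\chi$ by the substitution
\[
 \partial_{u_j}\mapsto\partial_{u_j},\qquad d\bar u_j\mapsto d\bar u_j,\qquad
 \partial_{w_j}\mapsto-d\bar y_j,\qquad d\bar w_j\mapsto\partial_{y_j}.
\]
\end{lem}

\begin{proof}
On each elliptic factor, the transform exchanges translations with twists by flat line bundles, also in families \cite[\S3]{Mu}. This gives the statement up to two constants independent of the sheaf. To find them, take the diagonal $\{u=w\}$. For its structure sheaf, $\chi(\partial_{w_j})=-\chi(\partial_{u_j})$ and $\chi(d\bar w_j)=\chi(d\bar u_j)$. Its transform is $\cP$, for which $\chi(\partial_{u_j})=\chi(d\bar y_j)\ne0$ and $\chi(\partial_{y_j})=\chi(d\bar u_j)\neq0$.
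\end{proof}

\section{A Maurer--Cartan element for linear Lagrangians}\label{sec:main}

\subsection{The main theorem}

A polarized Hodge structure of \emph{K3 type} is a rational quadratic space $T$ of signature $(2,k)$ together with an oriented positive plane $\sigma\subset T_\R$. Let $f_1,f_2$ be an oriented orthonormal basis of $\sigma$. Left multiplication by $f_1f_2$ is a complex structure on the even Clifford algebra $C^+(T)_\R$. It defines an abelian variety $\KS(T)$ up to isogeny, and these varieties form a polarized family over each component of the space of such $\sigma$ (see \cite{vG}). Rescaling the form by a positive rational number does not change $\KS(T)$. Put
\[
 \Lambda:=\langle1\rangle^{3}\oplus\langle-1\rangle^{6}\simeq U^3\oplus\langle-1\rangle^3 .
\]

\begin{thm}\label{thm:main}
Let $T$ be a polarized Hodge structure of K3 type such that a positive rational multiple of its form embeds isometrically into $\Lambda$. Then the Hodge conjecture holds for all powers of $\KS(T)$. The hypothesis is satisfied in each of the following cases:
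\begin{itemize}
\item[(i)] the form is similar to $T_d=U^2\oplus\langle-1,-1,-1,-d\rangle$ for some $d\in\Q_{>0}$;
\item[(ii)] $\dim T\le7$.
\end{itemize}
\end{thm}

The proof is given in section \ref{sec:proof}. The rest of this section presents the explicit solution on which it rests.

\subsection{Products of linear Lagrangians}\label{ssec:prod}

Let $N$ be a lattice with dual $M$, and put
\[
 X=(E\otimes N)\times(E\otimes M),
\]
with dual linear coordinates $q$ on $N_\C$ and $p$ on $M_\C$. A primitive sublattice $F\subset N$, with annihilator $F^\perp\subset M$, defines an abelian subvariety
\[
 L_F=(E\otimes F)\times(E\otimes F^\perp),
\]
which is Lagrangian for $\sum dq_j\wedge dp_j$. We write $\cO_F$ for its structure sheaf. For quadratic forms $\beta$ on $N_\C$ and $\beta'$ on $M_\C$, put
\[
 \eta(\beta,\beta')=\sum\beta_{jk}\,d\bar q_j\wedge\partial_{p_k}+\sum\beta'_{jk}\,d\bar p_j\wedge\partial_{q_k}.
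\]
By subsection \ref{ssec:chi}, the class $\chi_{\cO_F}(\eta(\beta,\beta'))$ depends only on $\beta|_F$ and $\beta'|_{F^\perp}$.

Fix an orientation of every $F$. Suppose that $G\subset F$ has corank one, so that $L_F$ and $L_G$ meet along a divisor. Choose $\nu\in F$ such that $F=\Z\nu\oplus G$ as oriented lattices, and $\ell\in G^\perp$ with $\ell(\nu)=1$. Since $\mathcal{H}om(\cO_F,\cO_G)=0$, a class in $\Ext^1(\cO_F,\cO_G)$ is a global section of $\mathcal{E}xt^1(\cO_F,\cO_G)$. Near a point of the intersection, it is represented by a homomorphism from the ideal of $L_F$ to $\cO_G$. Define
\[
 x_{GF}\in\Ext^1(\cO_F,\cO_G),\qquad x_{FG}\in\Ext^1(\cO_G,\cO_F)
\]
by sending the linear function $\nu(p)$, respectively $\ell(q)$, to $1$, and the linear functions vanishing on both Lagrangians to $0$. These classes depend only on the orientations, and they change sign when one orientation is reversed.

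\begin{lem}\label{lem:prod}
\begin{itemize}
\item[(i)] There is a universal constant $c_0\ne0$ such that
\[
 x_{FG}\,x_{GF}=c_0\,\chi_{\cO_F}(\eta(\ell^2,0)),\qquad
 x_{GF}\,x_{FG}=c_0\,\chi_{\cO_G}(\eta(0,\nu^2)).
\]
\item[(ii)] Let $F_0\subset G_1,G_2\subset F_1$ be a \emph{unimodular square}: each inclusion has corank one and $F_1/F_0=G_1/F_0\oplus G_2/F_0$. Then the products of the classes $x$ along the two paths from any corner to the opposite corner are equal.
\end{itemize}
\end{lem}

\begin{proof}
(i) Splitting $N=\Z\nu\oplus\ker\ell$ reduces us to $N=F=\Z$ and $G=0$, that is, to the curves $E\times0$ and $0\times E$ in $E\times E$. By Serre duality, $x_{FG}x_{GF}$ is a nonzero element of $\Ext^2(\cO_F,\cO_F)=\C\,\chi(d\bar q\wedge\partial_p)$. Exchanging $q$ and $p$ gives the second formula with the same constant.

(ii) A change of orientations multiplies both products by the same sign. So we may orient $G_j=\Z\nu_j\oplus F_0$ and $F_1=\Z\nu_1\oplus\Z\nu_2\oplus F_0$. Splitting off $\Z\nu_1\oplus\Z\nu_2$ makes the four sheaves external products. The classes on the edges in the direction $\nu_1$ are $x\boxtimes1$. Those in the direction $\nu_2$ are $1\boxtimes x$ between $F_0$ and $G_1$, and $-1\boxtimes x$ between $G_1$ and $F_1$. Exactly one of the two paths uses the last edge. Its sign cancels the Koszul sign of exchanging $x\boxtimes1$ and $1\boxtimes x$.
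\end{proof}

\begin{defn}
A \emph{configuration} is a finite graph whose vertices are primitive sublattices of $N$, whose edges are inclusions of corank one, and in which every $4$-cycle is a unimodular square. A \emph{representation with curvature $(\beta,\beta')$} consists of finite-dimensional complex vector spaces $W_F$ and linear maps $A_{GF}:W_F\to W_G$, one for each ordered pair of adjacent vertices, such that
\begin{gather}
 \sum_GA_{F'G}A_{GF}=0\qquad(F'\ne F),\label{Q1}\\
 \sum_{G\subset F}A_{FG}A_{GF}\otimes\ell_G^2=\Id\otimes\beta|_F,\qquad
 \sum_{G\supset F}A_{FG}A_{GF}\otimes\nu_G^2=\Id\otimes\beta'|_{F^\perp}.\label{Q2}
\end{gather}
Here $G$ runs over adjacent vertices, $\ell_G$ is a primitive functional on $F$ with kernel $G$, and $\nu_G$ is a primitive functional on $F^\perp$ with kernel $G^\perp$.
\end{defn}

\begin{prop}\label{prop:square}
Given such a representation, put $\cM=\bigoplus W_F\otimes\cO_F$ and $\alpha=\sum A_{GF}\otimes x_{GF}\in\Ext^1(\cM,\cM)$. Then $\alpha^2=c_0\,\chi_\cM(\eta(\beta,\beta'))$.
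\end{prop}

\begin{proof}
For $F'\ne F$, the product $x_{F'G}x_{GF}$ does not depend on $G$, by Lemma \ref{lem:prod} (ii). So the corresponding component of $\alpha^2$ vanishes by \eqref{Q1}. The diagonal components are given by Lemma \ref{lem:prod} (i) and \eqref{Q2}.
\end{proof}

\subsection{The configuration of type $D_4$}\label{ssec:D4}

From now on, $N=\Z^4\cup(\Z+\frac12)^4$ is the lattice of Hurwitz quaternions, with orthonormal basis $1,\bi,\bj,\bk$. Its dual $M$ consists of the vectors of $\Z^4$ with even coordinate sum. Put
\[
 d_1=\bi+\bj+\bk,\quad d_2=\bi-\bj-\bk,\quad d_3=-\bi+\bj-\bk,\quad d_4=-\bi-\bj+\bk .
\]
A permutation $\pi\in S_4$ defines the rotation $d_r\mapsto\sgn(\pi)d_{\pi(r)}$ of the cube. This rotation is conjugation by a quaternion $v_\pi$. We normalize it, up to sign, by $|v_\pi|^2=1$ for even $\pi$ and $|v_\pi|^2=2$ for odd $\pi$. The vectors $\pm v_\pi$ are then the shortest vectors of $N$ and of $M$, respectively. For $\pi,\rho$ of opposite parity,
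\begin{equation}\label{eq:ip}
 |\langle v_\pi,v_\rho\rangle|=
 \begin{cases}0&\text{if $\pi^{-1}\rho$ is a transposition,}\\
 1&\text{if $\pi^{-1}\rho$ is a $4$-cycle.}\end{cases}
\end{equation}

Consider the following $16+6$ cosets in $S_4$:
\[
 K_{r,a}=\{\pi\mid\pi(r)=a\},\qquad K_{\{a,b\}}=\{\pi\mid\pi\{1,2\}=\{a,b\}\}.
\]
The configuration has $48$ vertices:
\begin{itemize}
\item the two \emph{ends} $0$ and $N$;
\item $F_\pi=\Z v_\pi$ for even $\pi$, and $F_\pi=v_\pi^\perp\cap N$ for odd $\pi$;
\item for each of the $22$ cosets $K$, the lattice $F_K$ spanned by the $v_\pi$ with $\pi\in K$ even.
\end{itemize}
We join $F_\pi$ to the five $F_K$ with $\pi\in K$. We also join it to $0$ if $\pi$ is even, and to $N$ if $\pi$ is odd. In subscripts we abbreviate $F_\pi$ and $F_K$ to $\pi$ and $K$.

Let $s=(s_1,\dots,s_4)\in\C^4\setminus\{0\}$ satisfy $\sum s_a=0$. Put $W_\pi=W_K=\C$ and
\[
 W_0=W_N=\Big\{z\in\C^4\ \Big|\ \sum s_az_a=0\Big\}\Big/\C\,(1,1,1,1)\ \simeq\ \C^2 .
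\]
Write $\pi=(a,b,c,d)$ for the list of values of $\pi$, and $\epsilon_1,\dots,\epsilon_4$ for the standard basis of $\C^4$. The maps between $F_\pi$ and its six neighbours $Z$ are
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccc}
 Z&K_{1,a}&K_{2,b}&K_{3,c}&K_{4,d}&K_{\{a,b\}}&\text{end}\\ \hline
 A_{\pi Z}&1&1&s_d&s_c&1&z\mapsto z_a-z_b\\
 \sgn(\pi)A_{Z\pi}&-s_b&-s_a&1&1&s_a+s_b&s_b\epsilon_a-s_a\epsilon_b
\end{array}
\end{equation}
Regard $s$ as the linear functional on pure quaternions with $s(d_a)=s_a$, and define a quadratic form by $\gamma_s(x)=s(x\bi\bar x)$.

\begin{thm}\label{thm:D4}
This graph is a configuration, and \eqref{table} is a representation of it with curvature $(2\gamma_s,\gamma_s)$.
\end{thm}

We verify this in subsection \ref{ssec:check}. The matrices of the forms $\gamma_s$ are the nonzero linear combinations of
\[
 \gamma_1:x\mapsto\bi x\bi,\qquad\gamma_2:x\mapsto\bj x\bi,\qquad\gamma_3:x\mapsto\bk x\bi .
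\]
These are anticommuting symmetric involutions of $\R^4$. They commute with the complex structure $I:x\mapsto x\bi$.

\section{Interpretations and Examples}\label{sec:ex}

Nothing in this section is used in the proof.

\subsection{Necks and their balancing}

The class $\eta(\beta,\beta')$ is a first-order deformation of $X$. A single subtorus $L_F$ follows it only when $\beta|_F$ and $\beta'|_{F^\perp}$ vanish. One may picture $A_{FG}A_{GF}$ as the size of a neck opened along the divisor $L_F\cap L_G$. Then \eqref{Q2} says that the necks on $L_F$ balance its obstruction, and \eqref{Q1} is the compatibility condition where two necks cross.

\begin{exmp}
Let $N=\Z$, with vertices $0,N$, spaces $W_0=W_N=\C$, and $A_{0N}A_{N0}=s$. The curvature is $(s\ell^2,s\nu^2)$. This describes the smoothing of $(E\times0)\cup(0\times E)$ to a curve of genus two inside its Jacobian.
\end{exmp}

\begin{exmp}
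Let $N$ be generated by $\nu_1,\nu_2,\nu_3$ with $\sum\nu_a=0$, and let $\ell_a$ be a primitive functional killing $\nu_a$. Take the five vertices $0$, $\Z\nu_a$, $N$, each with $W=\C$. For $\sum s_a=0$, put
\[
 A_{a0}=A_{aN}=1,\qquad A_{0a}=-s_a,\qquad A_{Na}=s_a .
\]
This is a representation with curvature $\beta=\sum s_a\ell_a^2$, $\beta'=-\sum s_a\nu_a^2$. For instance, \eqref{Q2} at $\Z\nu_1$ reads $-s_1=s_2+s_3$. The five surfaces $L_F$ are a degeneration of the union $(C\times C)\cup\mathrm{Jac}(C)$, with $C$ of genus two, which Schoen smoothed in \cite{Sch}.
\end{exmp}

These examples have one and two parameters, and Theorem \ref{thm:D4} has three. Each parameter supplies one generator of the Clifford algebra in subsection \ref{ssec:outline}.

\subsection{Why non-transversal intersections are needed}

Suppose that any two of the $L_F$ meet in codimension at least two. Then there is no $\Ext^1$ between distinct $\cO_F$, so every $\alpha\in\Ext^1(\cM,\cM)$ is block diagonal. Elements of $\Ext^1(\cO_F,\cO_F)$ anticommute, so the trace of $\alpha^2$ over $W_F$ vanishes. Hence $\chi_\cM(\eta)$ can be a square only if $\chi_{\cO_F}(\eta)=0$ for every summand. Thus all the new deformations come from Lagrangians which meet along divisors.

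\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The outline of the proof}\label{ssec:outline}

Consider the anticommuting $8\times8$ matrices
\[
 \varepsilon=\bp0&1\\-1&0\ep,\qquad B_0=\bp1&0\\0&-1\ep,\qquad
 B_k=\bp0&\gamma_k\\ \gamma_k&0\ep\quad(k=1,2,3).
\]
Let $\mathcal B$ be the complex span of $1,B_0,\dots,B_3$. Let $Y=E^8\times E^8$, with coordinates $z=(u,y)$, and put
\[
 \cT=\left\{\bp B&\lambda\varepsilon\\ \lambda'\varepsilon&B\ep\ \middle|\ B\in\mathcal B,\ \lambda,\lambda'\in\C\right\}.
\]

\begin{prop}\label{prop:key}
There is a nonzero admissible bundle $\cF=\bigoplus\cF_i$ on $Y$ such that
\begin{itemize}
\item[(i)] $H_i=\left(\begin{smallmatrix}0&C_i^T\\C_i&0\end{smallmatrix}\right)$, where each $C_i$ is a real matrix having $1$ as an eigenvalue;
\item[(ii)] $[F_\mu]$ is the square of a class in $H^1(Y,\End\cF)$ for every $\mu\in\cT$.
\end{itemize}
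\end{prop}

We derive this from Theorem \ref{thm:D4} in subsection \ref{ssec:derive}. Assuming it, we prove Theorem \ref{thm:main} in five steps. Put $V=H_1(Y,\Q)=\Q(\ii)^{16}$ and $\xi=\mathrm{ch}_2(\cF)\in\bigwedge^4V^*$.

\medskip\noindent$\bullet$ \textbf{The family of tori.}
The space $\cT$ has the basis $1,\Gamma_1,\dots,\Gamma_6$, where
\[
 \Gamma_{k+1}=\bp B_k&0\\0&B_k\ep\ \ (0\le k\le3),\qquad
 \Gamma_5=\bp0&\varepsilon\\-\varepsilon&0\ep,\qquad
 \Gamma_6=\bp0&\varepsilon\\ \varepsilon&0\ep .
\]
The $\Gamma_k$ are rational and anticommute. The first five are symmetric with square $1$, and $\Gamma_6$ is antisymmetric with square $-1$. Hence the eight operators on $V$
\[
 z\mapsto\ii\,z,\qquad z\mapsto\bar z,\qquad z\mapsto\ii\,\Gamma_k\bar z\quad(1\le k\le6)
\]
anticommute, and their squares are $-1,1,1,1,1,1,1,-1$. Take an orthogonal basis $f_1,\dots,f_9$ of $\Lambda$ in which $f_1,f_2,f_9$ have square $1$ and the others have square $-1$. Letting $f_1f_2,\dots,f_1f_9$ act by these operators makes $V$ a $C^+(\Lambda)$-module. We have $V_\C=S\otimes\C^2$, where $S$ is the $16$-dimensional spin representation.

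Let $\cD$ be the space of oriented positive planes in $\Lambda_\R$. Each $\sigma\in\cD$ defines a complex structure on $V_\R$ by the Kuga--Satake rule, and so a complex torus $Y_\sigma$. The plane $\sigma_0=\langle f_1,f_2\rangle$ gives $Y$. The map $\sigma\mapsto T^{0,1}Y_\sigma$ identifies $\cD$ with an open subset of the $\Spin(\Lambda_\C)$-orbit of $T^{0,1}Y$, which is a seven-dimensional quadric.

The antilinear part of $\mathfrak{spin}(\Lambda_\R)$ is spanned by the $f_1f_k$ and $f_2f_k$ with $k\ge3$. It consists of the maps $z\mapsto\mu\bar z$ with $\mu\in\cT$, and $\cT$ is closed under transposition. The components $T^{0,1}Y\to T^{1,0}Y$ of these maps form the abelian nilpotent subalgebra whose exponential gives the standard affine chart of the quadric at $\sigma_0$. Therefore the tori $Y_\mu$, for small $\mu\in\cT$, are exactly the tori $Y_\sigma$ for $\sigma$ near $\sigma_0$.

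Let $v\in\langle f_3,\dots,f_9\rangle_\Q$ be a positive vector, and let $\cD_v$ be the component of $\{\sigma\mid\sigma\perp v\}$ containing $\sigma_0$. In our chart, $\cD_v$ is a linear hyperplane $\cT_v\subset\cT$. Since $V$ is a $C^+(v^\perp)$-module and $v^\perp$ has signature $(2,6)$, the $Y_\sigma$ with $\sigma\in\cD_v$ form a polarized family of abelian varieties.

\medskip\noindent$\bullet$ \textbf{The class $\xi$ is invariant and algebraic.}
By Proposition \ref{prop:key} (ii) and Theorem \ref{thm:HPT}, every line through the origin of $\cT$ contains a disc around the origin on which $\xi$ is $\mathrm{ch}_2$ of a holomorphic bundle. The locus where $\xi$ has type $(2,2)$ is analytic, so it contains a neighbourhood of $\sigma_0$. The complex structures in this neighbourhood span $\mathfrak{spin}(\Lambda_\R)$, and they annihilate $\xi$. Hence $\xi$ is $\Spin(\Lambda_\C)$-invariant.

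The locus in $\cD_v$ where $\xi$ is algebraic is a countable union of closed analytic subsets, by the properness of the components of the relative Hilbert scheme. By GAGA, it contains a disc in every line through the origin of $\cT_v$. If all these subsets were proper, a very general such line would meet their union in a countable set. Therefore $\xi$ is algebraic on $Y_\sigma$ for \emph{every} $\sigma\in\cD_v$.

\medskip\noindent$\bullet$ \textbf{The stabilizer of $\xi$.}
Let $I$ act diagonally on $\R^8$, and put
\[
 H=\bp0&I^T\\I&0\ep,\qquad\Theta=\ii\sum H_{jk}\,dz_j\wedge d\bar z_k\in{\textstyle\bigwedge^2}V^* .
\]
The matrix $I$ is antisymmetric and commutes with $\varepsilon$ and $\mathcal B$. So $\mu H$ is symmetric for all $\mu\in\cT$, which says that $\Theta$ has type $(1,1)$ on every $Y_\mu$. Thus $\Theta$ is also $\Spin(\Lambda_\C)$-invariant. Up to a scalar, $S$ has a unique invariant bilinear form, and it is symmetric. Hence $\Theta$ is the tensor product of this form with an alternating form on $\C^2$. By the first fundamental theorem of invariant theory, the $SO(S)$-invariants in $\bigwedge^4V_\C^*$ are the multiples of $\Theta^2$.

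We show that $\xi$ is not such a multiple. Let $0\ne\zeta\in\R^8$ be fixed by one of the $C_i$, and restrict constant forms to the complex plane spanned by $(\zeta,0)$ and $(0,\zeta)$. The form $\Theta$ restricts to zero, because $\langle\zeta,I\zeta\rangle=0$. By Proposition \ref{prop:key} (i), the form $\xi$ restricts to a nonzero constant times
\[
 \sum_i\operatorname{rank}(\cF_i)\,\langle\zeta,C_i\zeta\rangle^2>0
\]
times the volume form. So $\xi$ is not $SO(S)$-invariant.

As a representation of $\Spin(\Lambda_\C)$, we have $\mathfrak{so}(S)=\mathfrak{spin}(\Lambda_\C)\oplus\bigwedge^3\Lambda_\C$, and the second summand is irreducible. The stabilizer of $\xi$ in $O(S)$ therefore has Lie algebra $\mathfrak{spin}(\Lambda_\C)$, and it normalizes $\Spin(\Lambda_\C)$. This group has no outer automorphisms, and it contains its centralizer $\{\pm1\}$ in $O(S)$. Consequently
\begin{equation}\label{eq:stab}
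 \{g\in GL(S)\mid g\Theta=\Theta,\ g\xi=\xi\}=\Spin(\Lambda_\C).
\end{equation}

\medskip\noindent$\bullet$ \textbf{The Hodge conjecture for powers of $Y_\sigma$.}
Fix $\sigma\in\cD_v$. We use two known results.

First, there is an algebraic group $G\subset GL(V)$ whose invariants in the cohomology of each power of $Y_\sigma$ are exactly the algebraic classes. Indeed, homological and numerical equivalence agree on complex abelian varieties \cite{Li}, so their homological motives form a semisimple Tannakian category \cite{Ja}. The group $G$ is the kernel of the action of the motivic Galois group of $Y_\sigma$ on the Tate motive.

Second, write the Hodge structure $(\Lambda,\sigma)$ as $T'\oplus T''$, where $T''$ consists of the Hodge classes. Then $T'\subset v^\perp$ is irreducible and polarized. By Zarhin \cite{Za}, its endomorphism algebra is a totally real field or a CM field. Let $T'_\tau\subset T'_\C$ be the eigenspaces of this field. In the first case, the Hodge group $\Hg(\Lambda)_\C$ is $\prod_\tau SO(T'_\tau)$. In the second case, it is the group of all isometries of $T'_\C$ preserving every $T'_\tau$.

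Endomorphisms of $Y_\sigma$ are algebraic classes. So $G$ commutes with $\End_{C^+(\Lambda)}(V)$, which means $G_\C\subset GL(S)$. It also fixes the algebraic classes $\Theta$ and $\xi$. By \eqref{eq:stab}, $G_\C\subset\Spin(\Lambda_\C)$. Moreover, $G$ fixes the Hodge classes in $C^+(\Lambda)\subset\End(V)$, since these are endomorphisms too. As representations,
\[
 C^+(\Lambda)\simeq\bigoplus_j{\textstyle\bigwedge^{2j}}\Lambda,\qquad
 {\textstyle\bigwedge^j}\Lambda\simeq{\textstyle\bigwedge^{9-j}}\Lambda .
\]
Hence the image $\bar G\subset SO(\Lambda_\C)$ of $G_\C$ fixes every $\Hg(\Lambda)_\C$-invariant element of $\bigwedge^*\Lambda_\C$.

These invariants include the vectors of $T''$. In the totally real case, they include the volume element of each $T'_\tau$. In the CM case, they include the bivectors representing the operators which are $1$ on $T'_\tau$, $-1$ on $T'_{\bar\tau}$ and $0$ on the other summands. In both cases we get $\bar G\subset\Hg(\Lambda)_\C$. The Hodge group of $Y_\sigma$ surjects onto $\Hg(\Lambda)$ and contains $-1$, so it is the full preimage of $\Hg(\Lambda)$ in the spin group. Thus it contains $G$. Every Hodge class on a power of $Y_\sigma$ is therefore $G$-invariant, and hence algebraic.

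\medskip\noindent$\bullet$ \textbf{The quadratic forms.}
Let $T$ be as in Theorem \ref{thm:main}. After rescaling, $T\subset\Lambda$, and $T^\perp$ contains a positive rational vector $v$. The space $\langle f_3,\dots,f_9\rangle_\Q$ is isotropic, so it represents every rational number. By Witt's theorem we may assume that it contains $v$. After a reflection in $f_1$ if necessary, the period $\sigma$ of $T$ lies in $\cD_v$. The algebra $C^+(\Lambda)$ is simple of dimension $256$, so it is isomorphic to $V^8$ as a left module. It contains $C^+(T)$. Thus $\KS(T)$ is an isogeny factor of $Y_\sigma^8$, and the Hodge conjecture for its powers follows.

Case (i) holds because $T_d\oplus\langle d\rangle\simeq\Lambda$.

For case (ii), add copies of $\langle-1\rangle$ until $\dim T=7$. By Meyer's theorem, $T\simeq U^2\oplus\langle-a,-b,-c\rangle$ with $a,b,c>0$. After rescaling, $abc$ is a square. Then $\langle a,b,c\rangle\simeq\langle1,1,1\rangle$ over $\Q_p$ for all but finitely many primes $p$. Let $\lambda$ be the product of the exceptional primes, and consider
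\[
 \varphi=\lambda\langle a,b,c\rangle\oplus\langle-1,-1,-1\rangle,
\]
which has signed discriminant $\lambda$. It is hyperbolic over $\R$, and over every $\Q_p$ in which $\lambda$ is a square. Over the other $\Q_p$, its anisotropic part has dimension two, because an anisotropic quaternary form has square discriminant. By the Hasse--Minkowski theorem, $\varphi$ is Witt equivalent over $\Q$ to a binary form $\psi$. Since $\varphi$ is also Witt equivalent to $\Lambda\oplus(-\lambda T)$, we obtain $\Lambda\simeq\lambda T\oplus\psi$. This proves Theorem \ref{thm:main}. \qed

\begin{rem}
For very general $\sigma\in\cD_v$, the Hodge group of $Y_\sigma$ is $\Spin(v^\perp)$, and $S=S_+\oplus S_-$ is the sum of its half-spin representations. All divisor classes and Weil classes on powers of $Y_\sigma$ are invariant under $SO(S_+)\times SO(S_-)$. This group has dimension $56>36$, so it does not fix $\xi$, by \eqref{eq:stab}. Hence $\xi$ is not in the algebra generated by pull-backs of such classes.
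\end{rem}

\subsection{Checking the relations}\label{ssec:check}

We prove Theorem \ref{thm:D4}.

\medskip\noindent$\bullet$ \textbf{The lattices.}
Let $Q_\pi$ be $v_\pi^\perp\cap N$ for odd $\pi$, and $v_\pi^\perp\cap M$ for even $\pi$. Left multiplication by a unit reduces its description to the cases $v_\pi=1+\bi$ and $v_\pi=1$. There $Q_\pi$ is spanned, respectively, by the six vectors
\[
 \bj,\ \bk,\ \tfrac12(1-\bi\pm\bj\pm\bk)\qquad\text{and}\qquad
 \bi\pm\bj,\ \bi\pm\bk,\ \bj\pm\bk .
\]
Thus $Q_\pi$ is similar to the root lattice $A_3\subset\Z^4$, and $v_{\pi\circ(rr')}$ corresponds to $\pm(\epsilon_r-\epsilon_{r'})$. The five cosets containing $\pi$ correspond to the sublattices of $A_3$ cut out by $z_1,z_2,z_3,z_4$ and $z_1+z_2$. Each of these functionals takes the values $0,\pm1$ on the roots, and any two of the five sublattices span $A_3$.

It follows that $F_K$ is primitive of rank two, and that $F_K^\perp$ is spanned by the $v_\pi$ with $\pi\in K$ odd. Both lattices are of type $A_2$ for $K=K_{r,a}$, and of type $A_1^2$ for $K=K_{\{a,b\}}$.

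Two distinct cosets are disjoint or meet in a pair $\{\pi,\pi\tau\}$, with $\tau$ a transposition. So there are two kinds of $4$-cycles. One consists of $\pi$, $\pi\tau$ and two cosets. It is unimodular because two of the five sublattices span $A_3$. The other consists of an end, a coset $K$ and two elements $\pi,\pi'\in K$ of equal parity. It is unimodular because $v_\pi,v_{\pi'}$ form a basis of $F_K$ or of $F_K^\perp$.

\medskip\noindent$\bullet$ \textbf{Relation \eqref{Q1} between two permutations.}
Let $\pi=(a,b,c,d)\ne\pi'$. We list the terms $\sgn(\pi)A_{\pi'Z}A_{Z\pi}$. If $\pi'$ has the same parity as $\pi$, it is determined by its first two values. With $x\in\{c,d\}$, the terms are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
 (\pi'(1),\pi'(2))&(a,x)&(x,b)&(b,x)&(x,a)&(b,a)&(c,d),\,(d,c)\\ \hline
 \text{via the end}&s_b&s_a&-s_a&-s_b&-s_a-s_b&0\\
 \text{via a coset}&-s_b&-s_a&s_a&s_b&s_a+s_b&\text{none}
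\end{array}
\]
If the parities differ, there is a common neighbour only when $\pi'=\pi\tau$ for a transposition $\tau$. For $\tau=(12)$ the sum is $s_d+s_c+(s_a+s_b)$. For $\tau=(34)$ it is $-s_b-s_a+(s_a+s_b)$. For $\tau=(rr')$ with $r\le2<r'$ it is $-s_{\pi(r)}+s_{\pi'(r')}$. All these sums vanish.

\medskip\noindent$\bullet$ \textbf{Relation \eqref{Q1} between the other vertices.}
Let $K\cap K'=\{\pi,\pi\tau\}$. We must see that $\sgn(\pi)A_{K'\pi}A_{\pi K}$ is unchanged when $\pi$ is replaced by $\pi\tau$. For $\tau=(12)$ or $(34)$, the relevant entries of \eqref{table} are themselves unchanged. For $\tau=(rr')$ with $r\le2<r'$, the product is $1$ or $-s_{\pi(r)}s_{\pi(r')}$.

Between an end and a coset $K$, we sum over the elements of $K$ of one parity. For $K_{1,a}$ the two relations are
\[
 \sum_b(s_b\epsilon_a-s_a\epsilon_b)=-s_a(1,1,1,1)\equiv0,\qquad\sum_bs_b(z_a-z_b)=0 .
\]
For $K_{3,c}$, the triple $(a,b,d)$ runs through its cyclic permutations, and
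\[
 \sum_{\rm cyc}s_d(s_b\epsilon_a-s_a\epsilon_b)=0,\qquad\sum_{\rm cyc}(z_a-z_b)=0 .
\]
The cosets $K_{2,b}$ and $K_{4,d}$ give the same identities with the letters renamed. For $K_{\{a,b\}}$, the two terms cancel by antisymmetry in $a,b$. The two ends have no common neighbour.

\medskip\noindent$\bullet$ \textbf{Relation \eqref{Q2}.}
Let $\beta=2\gamma_s$ and $\beta'=\gamma_s$. Since $2\bi=d_1+d_2$,
\begin{equation}\label{eq:values}
 \beta(v_\rho)=s_{\rho(1)}+s_{\rho(2)}\ \ (\rho\text{ even}),\qquad
 \beta'(v_\rho)=-s_{\rho(1)}-s_{\rho(2)}\ \ (\rho\text{ odd}).
\end{equation}
We check the first equation of \eqref{Q2}. The second is the same computation with the parities exchanged, which changes the sign of both sides.

A quadratic form on a lattice of type $A_1$, $A_2$, $A_3$ or $D_4$ is determined by its values on the shortest vectors. In type $A_1^2$ we also need the two basis vectors to be $\beta$-orthogonal. This holds because they are $v$ and $\pm Iv$, and $\gamma_s$ commutes with $I$. So it suffices to evaluate both sides on each $v_\rho\in F$. As $\ell_G(v_\rho)\in\{0,\pm1\}$, we must show that the sum of $A_{FG}A_{GF}$, over the neighbours $G\subset F$ not containing $v_\rho$, is $s_{\rho(1)}+s_{\rho(2)}$.

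For $F$ of rank one, this is the last column of \eqref{table}.

For $F=F_K$, write $\rho=(a,b,c,d)\in K$. The other even elements of $K$ contribute $-s_c-s_d$ if $K$ is $K_{1,a}$ or $K_{2,b}$. They contribute $s_a+s_b$ in the remaining three cases.

For $F=F_\pi$ with $\pi=(a,b,c,d)$ odd, the five products $A_{\pi K}A_{K\pi}$ are $s_b$, $s_a$, $-s_d$, $-s_c$, $-s_a-s_b$. Here $\rho=\pi\tau$, and the sums are as required:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
 \tau&(12)&(34)&(13)&(14)&(23)&(24)\\ \hline
 \text{sum}&s_a+s_b&-s_c-s_d&-s_a-s_d&-s_a-s_c&-s_b-s_d&-s_b-s_c\\
 \rho\{1,2\}&\{a,b\}&\{a,b\}&\{b,c\}&\{b,d\}&\{a,c\}&\{a,d\}
\end{array}
\]

Finally let $F=N$. Put $R_{ab}(z)=(z_a-z_b)(s_b\epsilon_a-s_a\epsilon_b)$. Then $R_{ab}=R_{ba}$, and the sum of all six operators is zero on $W_N$. For odd $\pi$ we have $A_{N\pi}A_{\pi N}=-R_{\pi(1)\pi(2)}$. Let $\rho=(a,b,c,d)$. By \eqref{eq:ip}, we sum over the six $\pi$ which differ from $\rho$ by a $4$-cycle, and obtain
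\[
 -(2R_{cd}+R_{ac}+R_{ad}+R_{bc}+R_{bd})=R_{ab}-R_{cd}.
\]
Using $s_az_a+s_bz_b=-s_cz_c-s_dz_d$, we find
\[
 (R_{ab}-R_{cd})z=(s_a+s_b)z-(s_az_a+s_bz_b)(1,1,1,1).
\]
So this operator is $(s_a+s_b)\Id$ on $W_N$. Theorem \ref{thm:D4} is proved. \qed

\subsection{Deriving the bundle $\cF$}\label{ssec:derive}

We prove Proposition \ref{prop:key}. Let $\cM=\bigoplus W_F\otimes\cO_F$ be the sheaf on $X$ attached to subsection \ref{ssec:D4}. Its isomorphism class does not depend on $s$.

Use on $X$ the linear coordinates $x=(q,p/(1+\ii))\in\C^8$. The period lattice is commensurable with $\Z[\ii]^8$, and the tangent space of $L_F$ is still the complexification of $\mathfrak l_F:=F_\R\oplus F_\R^\perp$. For $B\in\mathcal B$, put
\[
 \omega(B,\lambda,\lambda')=\sum\big(B_{jk}\,d\bar x_j\wedge\partial_{x_k}
 +\lambda\varepsilon_{jk}\,d\bar x_j\wedge d\bar x_k
 +\lambda'\varepsilon_{jk}\,\partial_{x_j}\wedge\partial_{x_k}\big).
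\]

\begin{lem}\label{lem:seven}
Every class $\chi_\cM(\omega(B,\lambda,\lambda'))$ is the square of an element of $\Ext^1(\cM,\cM)$.
\end{lem}

\begin{proof}
If $B$ is in the span of $1$ and $B_0$, the class vanishes on each $\cO_F$. Indeed, in an orthonormal basis of $\R^4$ adapted to $F$, every term contains a vector tangent to $L_F$ or a form vanishing on $L_F$. On the other hand, since $2/(1+\ii)=1-\ii$,
\[
 \eta(2\gamma_s,\gamma_s)=(1-\ii)\,
 \omega\Big(\Big(\begin{smallmatrix}0&\gamma_s\\ \gamma_s&0\end{smallmatrix}\Big),0,0\Big).
\]
The lemma now follows from Theorem \ref{thm:D4} and Proposition \ref{prop:square}.
\end{proof}

\begin{lem}\label{lem:g}
There is $g\in SO(8,\Q)$ which commutes with $\varepsilon$, satisfies $g\mathcal Bg^{-1}=\mathcal B$, and has $\mathfrak l_F\cap g\mathfrak l_G=0$ for all vertices $F,G$.
\end{lem}

\begin{proof}
For a unit vector $a\in\R^3$, put $\gamma=\sum a_k\gamma_k$ and
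\[
 g=\cos\theta-\sin\theta\cdot B_0\sum a_kB_k .
\]
This matrix is orthogonal, commutes with $\varepsilon$ and normalizes $\mathcal B$. Identify $(\zeta',\zeta'')\in\R^8$ with $\zeta=\zeta'+\ii\,\zeta''\in\C^4$. Then $g$ becomes $\exp(\ii\,\theta\gamma)$, and $\mathfrak l_F=\{\bar\zeta=r_F\zeta\}$, where $r_F$ is $1$ on $F_\R$ and $-1$ on $F_\R^\perp$. If $\zeta\in\mathfrak l_G$ and $g\zeta\in\mathfrak l_F$, then $(r_G-gr_Fg)\zeta=0$.

The determinant of $r_G-gr_Fg$ is a Laurent polynomial in $e^{\ii\theta}$. Let $\Pi_\pm\subset\R^4$ be the eigenplanes of $\gamma$. The coefficient of $e^{4\ii\theta}$ is the product of the determinants of the quadratic forms $r_F|_{\Pi_+}$ and $r_G|_{\Pi_-}$. As $a$ varies, each of $\Pi_\pm$ runs over all complex lines of $(\R^4,I)$.

A nondegenerate real quadratic form $r$ on $\C^2$ is nondegenerate on a general complex line. To see this, write $r=r_1+\operatorname{Re}r_2$, with $r_1$ Hermitian and $r_2$ complex quadratic. Its determinant on $\langle v,Iv\rangle$ is $r_1(v)^2-|r_2(v)|^2$. If this vanished identically, unique factorization would give $r_2=l^2$ and $r_1=\pm|l|^2$ for a complex linear form $l$. Then $r$ would be degenerate.

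Rational points are dense on the sphere and on the circle. So we can choose a rational $a$ for which the finitely many Laurent polynomials are all nonzero, and then a rational point $(\cos\theta,\sin\theta)$ at which none of them vanishes.
\end{proof}

On $X\times X$, let $x$ denote the coordinates on the first factor, and let $x'$ denote $g$ applied to the coordinates on the second. By Lemma \ref{lem:g}, Lemma \ref{lem:seven} also holds for the classes $\omega'(B,\lambda,\lambda')$ defined by the same formula in $x'$. For a suitable integer $n>0$,
\[
 u=n(x-x'),\qquad w=n(x+x')
\]
defines an isogeny $f:X\times X\to E^8\times E^8$. We set
\[
 \cF:=\Phi\big(f_*(\cM\boxtimes\cM)\big).
\]

Consider a summand $L=L_F\times L_G$. By Lemma \ref{lem:g}, the map $u:L\to E^8$ is an isogeny. On the tangent space of $L$ we have $w=Cu$, where the real matrix $C$ is $1$ on $\mathfrak l_F$ and $-1$ on $g\mathfrak l_G$. Therefore
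\[
 \Phi(f_*\cO_L)=(u\times\Id)_*(w\times\Id)^*\cP
\]
is the direct image of a line bundle under an isogeny $L\times E^8\to Y$. It is a vector bundle with scalar curvature, given by the matrix $\left(\begin{smallmatrix}0&C^T\\C&0\end{smallmatrix}\right)$. The eigenspaces of $C$ are Lagrangian for $\varepsilon$, so $\varepsilon C$ and $\varepsilon C^T$ are symmetric. This says that $J=\Gamma_6$ anticommutes with the curvature matrix. Thus $\cF$ is admissible and satisfies (i).

For (ii), Lemma \ref{lem:seven} gives classes $\alpha,\alpha'$ of degree one with
\[
 \alpha^2=\chi_\cM(\omega(B,\lambda,\lambda')),\qquad
 \alpha'^2=\chi_\cM(\omega'(B,-\lambda,-\lambda')).
\]
The classes $\alpha\boxtimes1$ and $1\boxtimes\alpha'$ anticommute. So the square of their sum is $\chi_{\cM\boxtimes\cM}$ of
\begin{align*}
 \omega(B,\lambda,\lambda')+\omega'(B,-\lambda,-\lambda')
 ={}&\sum B_{jk}\,(d\bar u_j\wedge\partial_{u_k}+d\bar w_j\wedge\partial_{w_k})\\
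 &+\sum\varepsilon_{jk}\,(n^{-2}\lambda\,d\bar u_j\wedge d\bar w_k
   +4n^2\lambda'\,\partial_{w_j}\wedge\partial_{u_k}).
\end{align*}
The functors $f_*$ and $\Phi$ preserve products. Since $B$ is symmetric, the substitution of Lemma \ref{lem:FM} turns this element into $\sum\mu_{jk}\,d\bar z_j\wedge\partial_{z_k}$, where
\[
 \mu=\bp B&n^{-2}\lambda\varepsilon\\-4n^2\lambda'\varepsilon&B\ep .
\]
Every element of $\cT$ has this form. By \eqref{eq:chiF}, $[F_\mu]$ is a square. This proves Proposition \ref{prop:key} and completes the proof of Theorem \ref{thm:main}. \qed

\section{Concluding remarks}\label{sec:end}

Theorem \ref{thm:main} concerns abelian varieties. It does not produce an algebraic correspondence between a K3 surface and its Kuga--Satake variety. It also does not cover the eight-dimensional forms which are not similar to any $T_d$.

On the other hand, Theorem \ref{thm:HPT} and Proposition \ref{prop:square} hold in every dimension. What limits the result is the supply of solutions of the finite system \eqref{Q1}, \eqref{Q2}. The three solutions in this paper have one, two and three anticommuting curvature matrices, on lattices of rank one, two and four. A solution with four such matrices would be the natural input for Hodge structures of dimension nine, among which are those attached to Mumford's abelian fourfolds. We do not know whether one exists.

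\end{document}
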